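\documentclass[11pt]{amsart}

\usepackage{fullpage, amssymb, hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defe}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bGm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
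\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\disc}{disc}

\begin{document}
\title{Explicit Hodge generic hypersurfaces over $\bQ$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A recent theorem of Baldi, Binyamini, and Urbanik shows that every family of varieties over a number field has Hodge generic fibres defined over $\Qbar$. Their proof does not identify any such fibre, and they raise the problem of certifying one, in particular among hypersurfaces. We solve this problem for hypersurfaces of every degree $d\geq 3$ and every dimension, apart from four classical cases of abelian type. If $f$ is the Fermat form and $g$ is an integral form spanning a Lefschetz pencil with $f$, we prove that $nf+g=0$ has maximal Mumford--Tate group for \emph{every} integer $n$ beyond an explicit bound. This gives closed formulas for Hodge generic hypersurfaces over $\bQ$. We apply our result to the Hodge conjecture for their powers and to the Mumford--Tate conjecture.
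\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
The Mumford--Tate group of a smooth projective variety is a reductive group over $\bQ$ which governs the Hodge classes on all powers of the variety. In a family, this group is constant away from a countable union of proper subvarieties of the base, along which it drops. The points outside this union are called \emph{Hodge generic}. As $\Qbar$ is countable, it is not clear from the definition that any algebraic point is Hodge generic.

For $\ell$-adic monodromy groups, generic algebraic points are supplied by Hilbert's irreducibility theorem \cite[\S 10.6]{Serre}, \cite{Terasoma}. To pass from there to Mumford--Tate groups, one needs to know that Hodge classes are absolute. This holds for abelian varieties \cite{DeligneHodge}, but is open for hypersurfaces in general. The existence problem was recently settled by a different route, through Siegel's $G$-functions.

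\begin{thm}[{\cite[Theorem 1.3]{BBU}}]\label{t:BBU}
Let $X\to S$ be a smooth projective family defined over a number field. Then the Hodge generic points of $S(\Qbar)$ are analytically dense in $S(\bC)$.
\end{thm}

The same paper treats quasi-projective families and gives a density one statement when $S$ is open in $\bP^1$. Its method shows that a long enough list of suitable points contains a Hodge generic one, without saying which. In \cite[\S 1.2]{BBU}, the authors ask whether one can produce algebraic points that are certifiably Hodge generic. They construct finite sets of which any prescribed proportion less than one is Hodge generic, and they point out that they know no way to certify a given hypersurface. Explicit examples are delicate even for the much weaker property that a surface in $\bP^3$ has Picard number one; see \cite{Shioda} for prime degrees $d\geq 5$ and \cite{vL} for quartics.

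The purpose of this paper is to answer the question for hypersurfaces. We start with the group-theoretic input, which applies to arbitrary Hodge structures.

\subsection{Orbits of Hodge groups}
Let $(V,\psi)$ be a polarised $\bQ$-Hodge structure of weight $r>0$ and dimension $N$, with Hodge flag $F$ and Hodge numbers $h^{p,q}$. Set
\[
(G,\varepsilon):=\begin{cases} (\Sp(V,\psi),\,1) & \text{if $r$ is odd},\\ (\SO(V,\psi),\,1/2) & \text{if $r$ is even}.\end{cases}
\]
The Mumford--Tate group of $V$ is $\bGm\cdot H$, where $H\subseteq G$ is the Hodge group. We call it \emph{maximal} if $H=G$. The \emph{level} $w$ of $V$ is the largest value of $p-q$ for which $h^{p,q}\neq 0$.

\begin{thm}\label{t:codim}
Suppose $N\geq 6$, $w>0$, and $H\neq G$. Then the codimension of the orbit $H(\bC)F$ in the flag variety $G(\bC)F$ is at least
\[
\Theta:=\frac{\varepsilon}{4w^2}\sum_{p+q=r}(p-q)^2\,h^{p,q}.
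\]
\end{thm}

The proof compares dual Coxeter numbers and does not require a list of the subgroups of $G$.

\subsection{Main result}
Fix integers $r\geq 1$ and $d\geq 3$, and put $m:=r+2$.

\begin{defe}
The pair $(r,d)$ is \emph{admissible} if it is not one of $(1,3)$, $(2,3)$, $(2,4)$, $(4,3)$.
\end{defe}

The excluded cases are plane cubics, cubic surfaces, quartic surfaces, and cubic fourfolds. Their Hodge structures are of abelian type, so they can be studied by $\ell$-adic methods.

Let
\[
f:=x_1^d+\cdots+x_m^d,
\]
and let $g\in\bZ[x_1,\dots,x_m]$ be a nonzero form of degree $d$. We write $\|g\|$ for the sum of the absolute values of its coefficients. Let $X_z\subset \bP^{r+1}$ be the hypersurface $f+zg=0$. When $X_z$ is smooth, let $V_z:=H^r(X_z,\bQ)_{\mathrm{prim}}$.

\begin{defe}
The pencil $f+zg$ has \emph{large monodromy} if the Zariski closure of the monodromy group of the local system $(V_z)$ contains $G$.
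\end{defe}

For admissible $(r,d)$, Lefschetz pencils have large monodromy; see \S\ref{ss:monodromy}.

\begin{thm}\label{t:main}
Let $(r,d)$ be admissible, and suppose $f+zg$ has large monodromy. Let $n$ be an integer satisfying
\begin{equation}\label{eq:bound}
|n|\geq (2\|g\|)^{\kappa},\qquad \text{where } \kappa:=2^{d^{5m}}.
\end{equation}
Then the hypersurface $nf+g=0$ is smooth, and the Mumford--Tate group of its primitive cohomology is maximal. In particular, it is Hodge generic in the family of all smooth hypersurfaces of degree $d$ in $\bP^{r+1}$.
\end{thm}

\begin{rem}
We have made no attempt to optimise $\kappa$. What matters is that it is explicit and independent of $g$, and that there are no exceptional values of $n$ beyond the bound.
\end{rem}

\subsection{Periods near the Fermat hypersurface}
The period matrix of $X_z$ is the product of a matrix $Y(z)$ of $G$-functions and the period matrix of $X_0$. By the theory of Bombieri \cite{Bombieri} and the Chudnovskys \cite{CC}, for large $n$ the entries of $Y(1/n)$ satisfy no unexpected polynomial relation of bounded degree over $\bQ$. The plan of deriving such a relation from exceptional Hodge classes, by expanding around a fibre with complex multiplication, is due to Andr\'e \cite[Chapter IX]{AndreBook}, \cite{Andre95}.

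The obstacle, explained in \cite[\S 1.3]{BBU}, is that a Hodge class which is not known to be absolute constrains only the Hodge flag. This constraint may be lost when the periods of $X_0$ are eliminated. In \cite{BBU}, many fibres are treated simultaneously, so that the constraints outnumber the periods. This is why no individual fibre is certified there.

We perform the same kind of elimination with a single fibre. Up to a common factor and algebraic numbers, the periods of the Fermat hypersurface are monomials in just
\[
\tau:=\lfloor (d-1)/2\rfloor
\]
numbers. On the other hand, we deduce from Theorem \ref{t:codim} that \emph{any} drop of the Hodge group imposes more than $\tau$ conditions on the flag. Thus, at least one condition survives the elimination.

\subsection{Applications to explicit equations}
A convenient choice of $g$ is a power of a linear form.

\begin{thm}\label{t:explicit}
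Let $(r,d)$ be admissible. For every integer $n\geq 2^{2^{d^{6m}}}$, the hypersurface
\[
n\sum_{i=1}^m x_i^d+\Big(\sum_{i=1}^m 2^{(d-1)(i-1)}x_i\Big)^d=0
\]
is smooth and has maximal Mumford--Tate group.
\end{thm}

The uniformity in $g$ also allows us to prescribe congruences.

\begin{thm}\label{t:congruence}
There is an algorithm which, given an admissible pair $(r,d)$, an integral form $g_0$ of degree $d$ in $m$ variables, and a positive integer $M$, outputs a form congruent to $g_0$ modulo $M$ which defines a smooth hypersurface with maximal Mumford--Tate group.
\end{thm}

In particular, the hypersurfaces certified by Theorem \ref{t:main} are Zariski dense in the space of all hypersurfaces.

\subsection{Applications to the Hodge and Mumford--Tate conjectures}
As in \cite{BBU}, maximality has consequences for the conjectures on algebraic cycles.

\begin{thm}\label{t:conjectures}
Let $(r,d)$ be admissible, and suppose $f+zg$ has large monodromy.
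\begin{enumerate}
\item[(i)] Let $X$ be the hypersurface $nf+g=0$, where $n$ satisfies \eqref{eq:bound}. The Hodge conjecture holds for $X^k$ for all $k$ if $r$ is odd, and for all $k<\dim V_0$ if $r$ is even. If $r=2$, then $X$ has geometric Picard number one.
\item[(ii)] For each prime $\ell$, the $\ell$-adic Mumford--Tate conjecture holds for the primitive cohomology of $nf+g=0$ for all but finitely many integers $n$.
\end{enumerate}
\end{thm}

For Lefschetz pencils through the Fermat hypersurface, part (ii) replaces the set of density one in the Mumford--Tate part of \cite[Theorem 1.2]{BBU} by a cofinite set. Unlike our other results, it is not effective.

\subsection{Future directions}
We do not settle the question of \cite{BBU} for arbitrary families, since our argument needs a fibre whose periods have small transcendence degree. For the same reason, our examples are close to the Fermat hypersurface in the analytic topology. An effective form of the analytic density in Theorem \ref{t:BBU} therefore remains open.

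\subsection{Structure of the paper}
In \S\ref{s:prelim}, we recall the Hodge theory that we use. In \S\ref{s:orbits}, we prove Theorem \ref{t:codim} and apply it to hypersurfaces. In \S\ref{s:Gfunctions}, we prove an explicit statement about linear relations between values of $G$-functions, and in \S\ref{s:periods} we verify its hypotheses for the pencil $f+zg$. Theorem \ref{t:main} is proved in \S\ref{s:proof}, and Theorems \ref{t:explicit}, \ref{t:congruence}, and \ref{t:conjectures} in \S\ref{s:applications}.


\section{Hodge-theoretic preliminaries}\label{s:prelim}
This section contains standard material. In \S\ref{ss:Hodge}, we parametrise the orbit of a Hodge flag over a number field of bounded degree. In \S\ref{ss:Griffiths} and \S\ref{ss:monodromy}, we review the cohomology and the monodromy of hypersurfaces.

\subsection{Hodge groups}\label{ss:Hodge}
Let $V$, $F$, $G$, and $w$ be as in the introduction. The Hodge group $H$ is the smallest $\bQ$-subgroup of $G$ whose real points contain the circle acting on $V^{p,q}$ through $t\mapsto t^{p-q}$. It is connected and reductive \cite[\S 3]{DeligneHodge}.

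\subsubsection{}\label{sss:grading}
Let $\fh\subseteq\fg$ be the complex Lie algebras of $H\subseteq G$. Then $\fh$ contains the element $s$ acting on $V^{p,q}$ by $(p-q)/2$. Let $\fg^k$ and $\fh^k$ be the eigenspaces of $\ad s$ with eigenvalue $k\in\bZ$, and set
\[
c_k:=\dim\fg^k-\dim\fh^k.
\]
We have $c_k=0$ for $|k|>w$. Since both groups are reductive, we also have $c_k=c_{-k}$. The stabiliser of $F$ in $\fg$ is $\fg^{\geq 0}$. Hence, the codimension of $H(\bC)F$ in $G(\bC)F$ is
\[
c:=\sum_{k>0}c_k.
\]

\begin{lem}\label{l:param}
There exist a number field $E\subset\bC$ of degree at most $N!$, a flag $F_*$ in $V_E$, and a subspace $\fn\subset\End(V_E)$ of dimension $\dim H(\bC)F$ such that:
\begin{enumerate}
\item[(i)] every product of $w+1$ elements of $\fn$ is zero;
\item[(ii)] $F$ lies in the Zariski closure of $\exp(\fn_\bC)F_*$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a maximal torus of $H$ defined over $\bQ$, and let $E$ be its splitting field. The Galois group of $E$ permutes faithfully the weights of this torus on $V$, so $[E:\bQ]\leq N!$. As $2s$ is the derivative of a cocharacter of $H_\bC$, the element $s$ is $H(\bC)$-conjugate to an element $s_*$ of the Lie algebra of the torus which is defined over $E$.

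Let $F_*\in H(\bC)F$ be the corresponding conjugate of $F$. Its steps are sums of eigenspaces of $s_*$, so it is defined over $E$. Let $\fn$ be the sum of the negative eigenspaces of $\ad s_*$ on $\mathrm{Lie}(H)_E$. The eigenvalues of $s_*$ on $V_E$ lie in $[-w/2,w/2]$, which gives (i). The Lie algebra $\fn_\bC$ is complementary in $\fh$ to the stabiliser of $F_*$. Thus, $\exp(\fn_\bC)F_*$ is open in the irreducible variety $H(\bC)F$, which gives (ii).
\end{proof}

\subsection{Cohomology of hypersurfaces}\label{ss:Griffiths}
For this subsection, see \cite{Griffiths} or \cite[Chapter 6]{Voisin}. Suppose $X_z$ is smooth, and let $U_z:=\bP^{r+1}-X_z$. We identify $V_z$ with $H^{r+1}(U_z,\bQ)$ using the residue map. The Tate twist in this identification plays no role, and we number the Hodge filtration as on $X_z$.

\subsubsection{}
Let $\Omega:=\sum_i(-1)^ix_i\,dx_1\wedge\cdots\wedge\widehat{dx_i}\wedge\cdots\wedge dx_m$. For $b\in\bZ_{>0}^m$ such that $|b|:=\sum b_i$ is divisible by $d$, put
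\[
k(b):=|b|/d,\qquad
\omega_b(z):=(k(b)-1)!\,\frac{x^{b-1}\,\Omega}{(f+zg)^{k(b)}}\in V_z\otimes\bC,
\]
where $x^{b-1}:=\prod x_i^{b_i-1}$. Griffiths proved that the $\omega_b(z)$ with $k(b)\leq k$ span $F^{r+1-k}$. Moreover, $F^{r+1-k}/F^{r+2-k}$ is isomorphic to the part of degree $kd-m$ of the Jacobian ring of $f+zg$. Finally, for $k\geq1$ and a form $u$ of degree $kd-m+1$, we have the following equality in cohomology:
\begin{equation}\label{eq:reduction}
k\,\frac{u\,\partial_i(f+zg)\,\Omega}{(f+zg)^{k+1}}=\frac{(\partial_iu)\,\Omega}{(f+zg)^{k}}.
\end{equation}

\subsubsection{}\label{sss:HodgeNumbers}
Let
\[
A:=\{a\in\{1,\dots,d-1\}^m \mid d \text{ divides } |a|\}.
\]
Taking $z=0$, we see that $h^{r+1-k,k-1}$ is the number of $a\in A$ with $k(a)=k$. Thus, $N=\#A\leq d^{m-1}$, and the eigenvalues of $s$ are the numbers $m/2-k(a)$. The function $k(a)$ takes every integer value between $m/d$ and $m-m/d$, so
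\begin{equation}\label{eq:level}
w=m-2\lceil m/d\rceil\leq m(d-2)/d.
\end{equation}
For admissible $(r,d)$, we have $w>0$ and $N=\big((d-1)^m+(-1)^m(d-1)\big)/d\geq 6$.

\subsection{Monodromy}\label{ss:monodromy}
A pencil of hyperplane sections of a smooth projective variety is a \emph{Lefschetz pencil} if its axis meets the variety transversally, and each member is either smooth or has a single singular point which is an ordinary double point.

\begin{lem}\label{l:monodromy}
Let $(r,d)$ be admissible. Consider a Lefschetz pencil, either of hypersurfaces of degree $d$ in $\bP^{r+1}$, or of hyperplane sections of a smooth hypersurface of degree $d$ in $\bP^{r+2}$. Then the Zariski closure of its monodromy group on primitive cohomology contains $G$.
\end{lem}

\begin{proof}
In both cases, the primitive cohomology coincides with the vanishing cohomology. By \cite[\S 4.4]{WeilII}, the monodromy group acts absolutely irreducibly on it, and its Zariski closure contains $G$ unless $r$ is even and the group is finite. An absolutely irreducible finite group preserves a unique symmetric form up to scalars, and this form is definite. However, for even $r$, both $h^{r/2,r/2}$ and $h^{r/2+1,r/2-1}$ are nonzero by \S\ref{sss:HodgeNumbers}. The Hodge--Riemann relations then show that $\psi$ is indefinite.
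\end{proof}


\section{Orbits of Hodge groups}\label{s:orbits}
In \S\ref{ss:index}, we bound the dual Coxeter numbers of simple subalgebras of $\fg$. This leads to the proof of Theorem \ref{t:codim} in \S\ref{ss:codim}. In \S\ref{ss:hypCodim}, we show that $c>\tau$ for hypersurfaces.

\subsection{Dual Coxeter numbers}\label{ss:index}
A complex simple Lie algebra has a unique invariant form for which the coroot of a long root has square length $2$. We call it the \emph{normalised form}. The Killing form is $2h^\vee$ times the normalised form, where $h^\vee$ is the dual Coxeter number. If one simple Lie algebra is contained in another, the normalised form of the larger restricts to a positive integer multiple of that of the smaller. This integer is the \emph{Dynkin index} of the embedding \cite[\S 2]{Dynkin}.

Assume $N\geq 6$, so that $\fg$ is simple. Its normalised form is $(x,y)=\varepsilon\tr_V(xy)$. Its dual Coxeter number $h^\vee$ equals $N/2+1$ in the symplectic case and $N-2$ in the orthogonal case.

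\begin{lem}\label{l:dualCoxeter}
Let $\fg_1\subsetneq\fg$ be a simple subalgebra with dual Coxeter number $h_1^\vee$ and Dynkin index $j$. Then $h_1^\vee/j\leq h^\vee-1$.
\end{lem}

\begin{proof}
By inspection of the simple types, the dual Coxeter number is at most the dimension of any nontrivial representation. Hence, $h_1^\vee\leq N\leq 2(h^\vee-1)$, which settles the case $j\geq2$.

Suppose $j=1$. Since $\fg_1$ is not an ideal of $\fg$, it acts nontrivially, and therefore faithfully, on $\fg/\fg_1$. Let $x$ be the coroot of a long root of $\fg_1$. It acts semisimply on $\fg/\fg_1$ with integer eigenvalues, not all zero. Comparing Killing forms, we obtain
\[
4h^\vee-4h_1^\vee=\tr\big((\ad x)^2\mid \fg/\fg_1\big)>0.
\]
As dual Coxeter numbers are integers, $h_1^\vee\leq h^\vee-1$.
\end{proof}

\subsection{Proof of Theorem \ref{t:codim}}\label{ss:codim}
Write $\fh=\fz\oplus\bigoplus_{i\geq1}\fh_i$, where $\fz$ is the centre and the $\fh_i$ are simple, and decompose $s=s_0+\sum_{i\geq 1} s_i$ accordingly. The summands are orthogonal for the form $(\,,)$. Each $s_i$ is a rational multiple of the derivative of a cocharacter, because $s$ is. Thus, $s_i$ has rational eigenvalues on $V_\bC$, and $(s_i,s_i)\geq 0$.

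Let $h_i^\vee$ and $j_i$ be the dual Coxeter number and the Dynkin index of $\fh_i$. By Lemma \ref{l:dualCoxeter},
\[
\tr\big((\ad s)^2\mid\fh\big)=\sum_{i\geq1}\frac{2h_i^\vee}{j_i}(s_i,s_i)\leq 2(h^\vee-1)(s,s).
\]
Subtracting this from $\tr((\ad s)^2\mid\fg)=2h^\vee(s,s)$ and using $c_k=c_{-k}$, we find
\begin{equation}\label{eq:weighted}
\sum_{k>0}k^2c_k\geq (s,s)=\varepsilon\tr_V(s^2).
\end{equation}
The left-hand side is at most $w^2c$. Therefore, $c\geq\varepsilon\tr_V(s^2)/w^2=\Theta$. \qed

\subsection{The case of hypersurfaces}\label{ss:hypCodim}

\begin{prop}\label{p:codim}
Let $V$ be the primitive cohomology of a smooth hypersurface with $(r,d)$ admissible. If $H\neq G$, then $c>\tau$.
\end{prop}

We first show that $\Theta>\tau$ unless $(r,d)=(2,5)$, and then treat quintic surfaces separately.

\subsubsection{The trace of $s^2$}
For a $d$th root of unity $\zeta$, let $S_i(\zeta):=\sum_{j=1}^{d-1}(j/d-1/2)^i\zeta^j$. Detecting the condition $d\mid |a|$ with characters, we get
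\[
\tr_V(s^2)=\sum_{a\in A}\Big(\sum_{i=1}^m\Big(\frac{a_i}{d}-\frac12\Big)\Big)^2
=\frac1d\sum_{\zeta}\Big(mS_2S_0^{m-1}+m(m-1)S_1^2S_0^{m-2}\Big).
\]
At $\zeta=1$, we have $S_0=d-1$, $S_1=0$, and $S_2=\sigma:=(d-1)(d-2)/(12d)$. For $\zeta\neq1$, we have $S_0=-1$. Moreover, $\sum_{\zeta\neq1}S_2=-\sigma$ and $\sum_{\zeta\neq1}S_1^2=-d\sigma$. It follows that
\begin{equation}\label{eq:trace}
\tr_V(s^2)=\frac{m(d-1)(d-2)}{12d^2}\Big((d-1)^{m-1}-(-1)^m\big((m-1)d-1\big)\Big).
\end{equation}

\subsubsection{The case $r\geq3$}
If $(d-1)^{m-2}\geq 14m$, then \eqref{eq:level} and \eqref{eq:trace} give
\[
\Theta>\frac{(d-1)^{m-1}-2m(d-1)}{24m}\geq\frac{d-1}{2}\geq\tau.
\]
Only six admissible pairs with $r\geq3$ fail this condition. They are checked in Table \ref{ta:small}.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$(r,d)$ & $(3,3)$ & $(3,4)$ & $(3,5)$ & $(4,4)$ & $(5,3)$ & $(6,3)$\\ \hline
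$\tr_V(s^2)$ & $5/2$ & $15$ & $55$ & $42$ & $21/2$ & $16$\\ \hline
$w$ & $1$ & $1$ & $3$ & $2$ & $1$ & $2$\\ \hline
$\Theta$ & $5/2$ & $15$ & $55/9$ & $21/4$ & $21/2$ & $2$\\ \hline
$\tau$ & $1$ & $1$ & $2$ & $1$ & $1$ & $1$\\ \hline
\end{tabular}
\vspace{0.8em}
\caption{Admissible pairs with $r\geq3$ and $(d-1)^{m-2}<14m$}
\label{ta:small}
\end{table}

\subsubsection{Curves and surfaces}
For $r=1$, we have $\Theta=(d-1)(d-2)/4$, which exceeds $\tau$ for $d\geq4$. For $r=2$, we have $\Theta=(d-1)(d-2)(d-3)/24$, which exceeds $\tau$ for $d\geq6$.

\subsubsection{Quintic surfaces}
Here, $h^{2,0}=4$, $h^{1,1}=44$, and $\tau=2$. Inequality \eqref{eq:weighted} reads $c_1+4c_2\geq4$, so we may assume $c_2>0$.

Let $\fm$ be the orthogonal complement of $\fh$ in $\fg$. Then $[\fh,\fm]\subseteq\fm$ and $\dim\fm^k=c_k$. Choose a nonzero $y\in\fm^2$. It kills $V^{1,1}$ and is nonzero on $V^{0,2}$. The restriction of $x\in\fg^{-1}$ to $V^{1,1}$ can be any linear map $V^{1,1}\to V^{0,2}$, and $[y,x]$ agrees with $y\circ x$ on $V^{1,1}$. Hence, $\ad y$ has rank at least $44$ on $\fg^{-1}$. But it sends $\fh^{-1}$, which has codimension $c_1$, into $\fm^1$, which has dimension $c_1$. Thus, $2c_1\geq44$, and $c>\tau$. This completes the proof of Proposition \ref{p:codim}. \qed


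\section{Values of $G$-functions}\label{s:Gfunctions}
In this section, we show that linear relations between values of $G$-functions at $1/n$ come from functional relations. Statements of this kind are well known \cite{Bombieri, CC, AndreBook}. We include a proof because we need an explicit bound which allows the functions to be linearly dependent. The method is that of the Chudnovskys \cite{CC}; see also \cite[Chapter VIII]{DGS}. The result is stated in \S\ref{ss:lift} and proved in \S\ref{ss:liftProof}, after a classical lemma in \S\ref{ss:Shid}.

\subsection{Statement of the result}\label{ss:lift}
For a polynomial $Q$, we continue to write $\|Q\|$ for the sum of the absolute values of its coefficients.

\begin{prop}\label{p:lift}
Let $y\in\bQ[\![z]\!]^\mu$ be a column vector whose first coordinate is $1$ and whose coordinates are not all rational functions. Let $\delta\geq1$ be an integer and $\Lambda\geq2$ a real number. Assume the following.
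\begin{enumerate}
\item[(i)] The coefficient of $z^j$ in $y$ is $O(\Lambda^j)$, and the coefficients of $z^0,\dots,z^j$ have a common denominator $q_j=O(\Lambda^j)$.
\item[(ii)] We have $\Delta y'=By$, where $\Delta\in\bZ[z]$ and $B\in M_\mu(\bQ[z])$ have degree at most $\delta$, $\Delta(0)\neq0$, and $\|\Delta\|\leq\Lambda$.
\end{enumerate}
Let $n$ be an integer with $|n|\geq\Lambda^{60\delta\mu^2}$, and put $\xi:=1/n$. If a row vector $v\in\bQ^\mu$ satisfies $v\,y(\xi)=0$, then there is a row vector $\lambda\in\bQ[z]^\mu$ with $\lambda y=0$ and $\lambda(\xi)=v$.
\end{prop}

Note that $\Delta$ has no zero in the disc $|z|\leq|\xi|$, since there $|\Delta(z)-\Delta(0)|<1$.

\subsection{Shidlovskii's lemma}\label{ss:Shid}
Let $\nabla:=d/dz-B/\Delta$, so that $\nabla y=0$. The next lemma is a step in Shidlovskii's zero estimate \cite[Chapter 3]{Shidlovskii}.

\begin{lem}\label{l:Shid}
There is a constant $\delta_1$ such that every $\nabla$-stable subspace of $\bQ(z)^\mu$ is cut out by row vectors in $\bQ[z]^\mu$ of degree at most $\delta_1$.
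\end{lem}

\begin{proof}
Near the ordinary point $0$, a stable subspace is spanned by holomorphic solutions of $\nabla$. The minors of all matrices of such solutions lie in a fixed finite-dimensional $\bC$-vector space $\cE$ of germs. By Cramer's rule, the subspace is cut out by row vectors whose entries are rational functions of the form $e_1/e_2$ with $e_1,e_2\in\cE$. Fix a $\bC(z)$-basis of the $\bC(z)$-span of $\cE$. The coordinates of elements of $\cE$ in this basis have bounded degree, and $e_1/e_2$ is a ratio of two such coordinates. Clearing denominators gives the result.
\end{proof}

\subsection{Proof of Proposition \ref{p:lift}}\label{ss:liftProof}
Let $\nu\geq2$ be the dimension of the $\bQ(z)$-span of the coordinates of $y$. After reordering, we may assume that $y_1=1,y_2,\dots,y_\nu$ is a basis of this span. The module
\[
\cR:=\{\lambda\in\bQ[z]^\mu\mid\lambda y=0\}
\]
is saturated of rank $\mu-\nu$. Hence, $\cR(\xi):=\{\lambda(\xi)\mid\lambda\in\cR\}$ has dimension $\mu-\nu$. It suffices to find $\nu$ linearly independent vectors in $\bQ^\mu$ which are annihilated by both $\cR(\xi)$ and $v$. We may assume $v\in\bZ^\mu$.

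Let $L$ be an integer tending to infinity. Implied constants below may depend on everything except $L$. Put
\[
\eta:=\frac1{4\delta\mu},\qquad M:=\Big\lfloor\frac{(1-\eta)L}{\nu-1}\Big\rfloor,\qquad J:=L+\Big\lceil\frac{L}{3\mu}\Big\rceil.
\]
Observe that $L/\mu-1\leq M\leq L$.

\subsubsection{Pad\'e approximants}
We seek a nonzero $Q_*\in\bZ[z]$ of degree at most $L$ such that the coefficients of $z^{L+1},\dots,z^{L+M}$ in $Q_*y_2,\dots,Q_*y_\nu$ vanish. After multiplication by $q_{L+M}$, this is a system of at most $(1-\eta)L$ equations in $L+1$ unknowns, with integer coefficients of size $O(\Lambda^{4L})$. Siegel's lemma provides a solution with $\|Q_*\|\leq\Lambda^{4L/\eta+o(L)}$.

Fix a nonzero $\theta\in\bZ[z]$ such that every coordinate of $\theta y$ is a $\bZ[z]$-linear combination of $y_1,\dots,y_\nu$, and set $Q:=\theta Q_*$. Then there is a vector $P\in\bQ[z]^\mu$ such that
\[
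\deg Q,\ \deg P\leq L+O(1),\qquad \ord_0(Qy-P)>L+M,\qquad \|Q\|\leq\Lambda^{16\delta\mu L+o(L)}.
\]

\subsubsection{Derivatives}
For $t\geq0$, define
\[
P_t:=\frac{\Delta^t}{t!}\nabla^tP,\qquad Q_t:=\frac{\Delta^t}{t!}Q^{(t)}\in\bZ[z],\qquad \rho_t:=Q_ty-P_t=\frac{\Delta^t}{t!}\nabla^t(Qy-P).
\]
We have $(t+1)P_{t+1}=\Delta P_t'-BP_t-t\Delta'P_t$, and the $\rho_t$ satisfy the same recursion. Thus, $P_t$ is a polynomial vector, and
\begin{equation}\label{eq:degord}
\deg P_t\leq L+\delta t+O(1),\qquad \ord_0\rho_t>L+M-t.
\end{equation}

\subsubsection{Independence over $\bQ(z)$}
We claim that $P_0,\dots,P_{\nu-1}$ are linearly independent over $\bQ(z)$ for large $L$. Let $W$ be the span of all the $\nabla^tP$. It is $\nabla$-stable and is spanned by the first $\dim W$ of these vectors, so we must show that $\dim W\geq\nu$.

Let $\lambda$ be a polynomial row vector of degree at most $\delta_1$ which annihilates $W$. Then $Q\cdot\lambda y=\lambda\rho_0$, whence $\ord_0(\lambda y)\geq M-O(1)$. Now $\lambda y$ lies in a finite-dimensional space of power series independent of $L$, and the nonzero elements of this space have bounded order. So $\lambda\in\cR$ when $L$ is large. Lemma \ref{l:Shid} then shows that $W$ has codimension at most $\mu-\nu$, as claimed.

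\subsubsection{Independence at $\xi$}
Consider the nonzero polynomial vector $P_0\wedge\cdots\wedge P_{\nu-1}$. Its degree is at most $\nu L+O(1)$. Substituting $P_t=Q_ty-\rho_t$ and using $y\wedge y=0$, we see that its order at $0$ is at least $(\nu-1)(L+M)-O(1)$. Its order $k$ at $\xi$ therefore satisfies
\[
k\leq L-(\nu-1)M+O(1)\leq\eta L+O(1).
\]
As $\Delta(\xi)\neq0$, the vector $\Pi:=P\wedge\nabla P\wedge\cdots\wedge\nabla^{\nu-1}P$ also has order $k$ at $\xi$. Extending $\nabla$ to the exterior power by the Leibniz rule, we get $(\nabla^k\Pi)(\xi)\neq0$. But $\nabla^k\Pi$ is a sum of wedge products of vectors $\nabla^tP$ with $t<k+\nu$. We conclude that the vectors
\begin{equation}\label{eq:vectors}
P_t(\xi),\qquad 0\leq t<k+\nu,
\end{equation}
span a space of dimension at least $\nu$.

\subsubsection{The arithmetic estimate}
Let $t<k+\nu$, so that $\delta t\leq L/(4\mu)+O(1)$. For large $L$, \eqref{eq:degord} gives
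\[
\deg P_t\leq J,\qquad \ord_0\rho_t\geq J+\frac{L}{3\mu}.
\]
If $\lambda$ belongs to a fixed basis of $\cR$, then $\lambda P_t=-\lambda\rho_t$ has degree at most $J+O(1)$ and order at least $J+L/(3\mu)$, so it vanishes. Hence, $\cR(\xi)$ annihilates the vectors \eqref{eq:vectors}.

Next, $P_t$ is the truncation of $Q_ty$ in degree $J$, and $\rho_t$ is the remaining tail. Thus, $q_JP_t$ has integer coefficients. Since $v\,y(\xi)=0$, we obtain
\[
I_t:=q_Jn^J\,vP_t(\xi)=-q_Jn^J\,v\rho_t(\xi)\in\bZ.
\]
We have $\|Q_t\|\leq\Lambda^t2^{\deg Q}\|Q\|\leq\Lambda^{(16\delta\mu+2)L+o(L)}$, and the coefficient of $z^j$ in $\rho_t$ is $O(\|Q_t\|\Lambda^j)$. Summing a geometric series gives
\[
|I_t|=O\Big(\Lambda^J|n|^J\,\|Q_t\|\,(\Lambda/|n|)^{J+L/(3\mu)}\Big).
\]
As $J+L/(3\mu)\leq2L$ and $|n|^{1/(3\mu)}\geq\Lambda^{20\delta\mu}$, this yields
\[
|I_t|\leq\Lambda^{(6-4\delta\mu)L+o(L)}.
\]
Since $\delta\mu\geq2$, the integers $I_t$ all vanish for large $L$. So $v$ also annihilates the vectors \eqref{eq:vectors}, and the proposition is proved. \qed


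\section{Periods near the Fermat hypersurface}\label{s:periods}
We now make the Gauss--Manin connection of the pencil $f+zg$ explicit. In \S\ref{ss:GM} and \S\ref{ss:Taylor}, we bound the connection matrix and the Taylor coefficients of its solution. In \S\ref{ss:relations}, we apply Proposition \ref{p:lift}. In \S\ref{ss:Fermat}, we recall the periods of the central fibre. Throughout, we set
\[
C:=2\|g\|\geq2,\qquad \delta:=d^{2m},
\]
and write $\omega(z)$ for the column vector $(\omega_a(z))_{a\in A}$.

\subsection{The connection matrix}\label{ss:GM}
The following lemma is the usual Griffiths--Dwork reduction, carried out with Macaulay matrices.

\begin{lem}\label{l:GM}
There exist $\Delta\in\bZ[z]$ and $B_0\in M_N(\bQ[z])$ of degree at most $\delta$, with $\Delta(0)\neq0$ and $\|\Delta\|\leq C^{d\delta}$, such that the following hold wherever $\Delta(z)\neq0$:
\begin{enumerate}
\item[(i)] $X_z$ is smooth;
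\item[(ii)] the $\omega_a(z)$ with $a\in A$ and $k(a)\leq k$ form a basis of $F^{r+1-k}$;
\item[(iii)] the Gauss--Manin derivative is given by $\Delta\,\partial_z\omega=B_0\,\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
For $1\leq k\leq m$, the forms of degree $kd-m$ have a basis consisting of the monomials $x^{b-1}$ with $k(b)=k$. Define an endomorphism $\Phi_k(z)$ of this space as follows. It fixes $x^{b-1}$ if $b\in A$. Otherwise, it sends $x^{b-1}$ to $x^{b-1}x_i^{1-d}\,\partial_i(f+zg)$, where $i$ is the first index with $b_i\geq d$. Put
\[
\Delta:=\prod_{k=1}^m\det\Phi_k(z).
\]
The matrix of $\Phi_k(0)$ is diagonal with entries $1$ and $d$, so $\Delta(0)\neq0$. The entries of $\Phi_k(z)$ have degree at most one in $z$, and the sizes of these matrices add up to at most $\binom{md}{m}\leq(3d)^m\leq\delta$. In each column, the norms of the entries add up to at most $d(1+\|g\|)\leq C^d$. This gives the bounds on $\Delta$.

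Suppose $\Delta(z)\neq0$. Then every form of degree $kd-m$ is the sum of an element of the Jacobian ideal and a combination of the $x^{a-1}$ with $a\in A$ and $k(a)=k$. For $k=m$, there is no such $a$. So the Jacobian ideal contains all forms of degree $md-m$, which proves (i). By \S\ref{ss:Griffiths}, the classes in (ii) span $F^{r+1-k}$, and their number is its dimension.

Finally, $\partial_z\omega_a$ has a pole of order $k(a)+1\leq m$ and numerator $-k(a)!\,gx^{a-1}$. To write it in the basis $\omega$, we decompose the numerator using $\Phi_{k(a)+1}^{-1}$, lower the order of the pole using \eqref{eq:reduction}, and repeat. Each $\Phi_k^{-1}$ is used at most once, and the other steps have constant coefficients. Cramer's rule now gives (iii), with $\deg B_0\leq\delta$.
\end{proof}

\subsection{Taylor coefficients}\label{ss:Taylor}
For small $z$, identify $V_z$ with $V_0$ by parallel transport, and define $Y(z)$ by
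\[
\omega(z)=Y(z)\,\omega(0).
\]
Then $Y(0)$ is the identity and $\Delta Y'=B_0Y$.

\begin{lem}\label{l:Taylor}
The entries of $Y$ lie in $\bQ[\![z]\!]$. The coefficient of $z^j$ is $O(C^j)$, and the coefficients of $z^0,\dots,z^j$ have the common denominator
\[
d^{2(j+m)}\lcm(1,\dots,j)^m=O\big(C^{(2d+2m)j}\big).
\]
\end{lem}

\begin{proof}
At $z=0$, relation \eqref{eq:reduction} shows that $\omega_b(0)=0$ if some $b_i$ is divisible by $d$. It also gives
\[
\omega_{a'+dl}(0)=\prod_{i=1}^m(a_i'/d)_{l_i}\cdot\omega_{a'}(0),\qquad a'\in A,\quad l\in\bZ_{\geq0}^m,
\]
where $(\alpha)_k:=\alpha(\alpha+1)\cdots(\alpha+k-1)$. Expand $\omega_a(z)$ in powers of $z$; the expansion converges uniformly on any compact cycle in $U_0$ when $z$ is small. We find that the coefficient of $z^j$ in $Y_{a,a'}$ is
\begin{equation}\label{eq:coefficient}
\frac{(-1)^j}{j!}\sum_l\gamma_l\prod_{i=1}^m(a_i'/d)_{l_i},
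\end{equation}
where $\gamma_l\in\bZ$ is the coefficient of $x^{a'+dl}$ in $g^jx^a$. Only multi-indices with $|l|=j+k(a)-k(a')$ contribute, and for these $\big||l|-j\big|\leq m$.

The product in \eqref{eq:coefficient} is at most $\prod l_i!\leq(j+m)!$, and $\sum|\gamma_l|\leq\|g\|^j$. So \eqref{eq:coefficient} has absolute value at most $(j+m)^m\|g\|^j=O(C^j)$.

We turn to the denominators. For $\alpha\in\frac1d\bZ$, the number $(\alpha)_k/k!$ is a binomial coefficient up to sign, hence is integral at the primes not dividing $d$. Since $d^k(\alpha)_k\in\bZ$ and every prime divides $k!$ at most $k$ times, we get $d^{2k}(\alpha)_k/k!\in\bZ$. It remains to show that $\lcm(1,\dots,j)^m\prod l_i!/j!$ is an integer. For a prime $p$, the $p$-adic valuation of $j!/\prod l_i!$ is
\[
\sum_{k\geq1}\Big(\lfloor j/p^k\rfloor-\sum_i\lfloor l_i/p^k\rfloor\Big).
\]
The terms with $p^k>j$ are nonpositive. Each of the other terms is at most $(j-|l|)p^{-k}+m(1-p^{-k})\leq m$, as required. The final estimate follows from $\lcm(1,\dots,j)=O(4^j)$.
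\end{proof}

\subsection{Relations of bounded degree}\label{ss:relations}
We write elements of $V_0\otimes\bC$ as row vectors with respect to the basis $\omega(0)$, and let $G(\bC)$ act on them from the right. The rows of $Y(z)$ are then the classes $\omega_a(z)$.

\begin{prop}\label{p:relations}
Suppose $(r,d)$ is admissible and $f+zg$ has large monodromy. Let $D\geq1$, and let $n$ be an integer with
\[
|n|\geq C^{60\,d\,\delta^2D\,(D+1)^{2N^2}}.
\]
Put $\xi:=1/n$. Then $\Delta$ has no zero in the disc $|z|\leq|\xi|$. Moreover, every polynomial on $N\times N$ matrices which has rational coefficients, has degree at most $D$, and vanishes at $Y(\xi)$, vanishes on $Y(\xi)\,G(\bC)$.
\end{prop}

\begin{proof}
Let $y$ be the vector of all monomials of degree at most $D$ in the entries of $Y$, starting with $1$. Its length is $\mu\leq(D+1)^{N^2}$. Its coordinates are not all rational, as the monodromy is nontrivial. By the Leibniz rule, $\Delta y'=By$ with $\deg B\leq\delta$. By Lemma \ref{l:Taylor}, the coefficient of $z^j$ in $y$ is $O((j+1)^DC^j)$, and the coefficients up to degree $j$ have a common denominator which is $O(C^{(2d+2m)Dj})$. Thus, Proposition \ref{p:lift} applies with $\Lambda:=C^{d\delta D}$. In particular, $\Delta$ has no zero in the disc.

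Let $R$ be a polynomial as in the statement. Proposition \ref{p:lift} gives a polynomial $\widetilde R(z,\cdot)$ such that $\widetilde R(\xi,\cdot)=R$ and $\widetilde R(z,Y(z))=0$. Analytic continuation along loops avoiding the zeros of $\Delta$ replaces $Y$ by $Y\gamma$, where $\gamma$ runs through the whole monodromy group. Hence, $R(Y(\xi)\gamma)=0$ for all $\gamma$ in this group, and so for all $\gamma$ in its Zariski closure.
\end{proof}

\subsection{Periods of the Fermat hypersurface}\label{ss:Fermat}
Let $K:=\bQ(e^{2\pi i/(4d)})$, and put $u_j:=\Gamma(j/d)/\sqrt\pi$ for $1\leq j\leq d-1$. The following computation is classical; cf.\ \cite[\S 7]{DeligneHodge}.

\begin{lem}\label{l:Fermat}
There is a basis $(v_a)_{a\in A}$ of $V_0\otimes K$ such that
\[
\omega_a(0)=\pi^{m/2}\chi_a(u_1,\dots,u_\tau)\,v_a,
\]
where each $\chi_a$ is a Laurent monomial with exponents in $[-m,m]$.
\end{lem}

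\begin{proof}
The affine hypersurface $\{f=1\}\subset\bC^m$ is a finite unramified cover of $U_0$, so its rational homology surjects onto that of $U_0$. By \cite{Pham}, it deformation retracts onto the union of the translates of the simplex
\[
\Sigma:=\{x\in\bR_{\geq0}^m\mid f(x)=1\}
\]
by $m$-tuples $\zeta$ of $d$th roots of unity. The pullback of $\omega_a(0)$ is $(k(a)-1)!\,x^{a-1}\Omega$. Substituting $t_i=x_i^d$ and using Dirichlet's integral, we see that its integral over $\zeta\Sigma$ is
\[
\pm\,\zeta^a\,d^{1-m}\prod_{i=1}^m\Gamma(a_i/d).
\]
It follows that $\omega_a(0)$ is $\pi^{m/2}\prod_iu_{a_i}$ times an element of $V_0\otimes K$. By the reflection formula, $u_ju_{d-j}=1/\sin(\pi j/d)\in K$. Also, $u_{d/2}=1$ if $d$ is even. This allows us to eliminate the $u_j$ with $j>\tau$.
\end{proof}


\section{Proof of the main theorem}\label{s:proof}
In this section, we prove Theorem \ref{t:main}. Let $\xi:=1/n$, so that the hypersurface in question is $X_\xi$.

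\subsection{Choice of the degree}
Put $\beta:=d^m$. Since $d,m\geq3$, we have $3N\leq\beta$, $3m^2\leq\beta$, $4d\leq\beta$, $60d\leq\beta^2$, and $\delta=\beta^2$. Set
\[
D_0:=\beta^{3N^2},\qquad D:=mND_0.
\]
Then $D+1\leq\beta^{4N^2}$, and therefore
\[
60\,d\,\delta^2D\,(D+1)^{2N^2}\leq\beta^{6+4N^2+8N^4}\leq\beta^{9N^4}\leq 2^{\beta^5}=\kappa.
\]
Thus, Proposition \ref{p:relations} applies with this value of $D$. By Lemma \ref{l:GM}, $X_z$ is smooth for $|z|\leq|\xi|$, and we identify $V_\xi$ with $V_0$ by parallel transport in this disc.

Let $F$ and $H$ be the Hodge flag and the Hodge group of $V_\xi$, and let $e:=\dim G(\bC)F\leq N^2/2$. Suppose, for a contradiction, that $H\neq G$. By Proposition \ref{p:codim},
\begin{equation}\label{eq:deficit}
\dim H(\bC)F+\tau\leq e-1.
\end{equation}

\subsection{Coordinates on the flag variety}
Let $T$ be an invertible matrix with rows and columns indexed by $A$. It defines a flag in $V_0\otimes\bC$, whose step $F^{r+1-k}$ is spanned by the rows with $k(a)\leq k$. For each $k=1,\dots,m-1$, choose a maximal minor of the submatrix formed by these rows, and multiply the chosen minors together. We call the resulting products the \emph{Pl\"ucker coordinates} of $T$.

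The Pl\"ucker coordinates are homogeneous polynomials in the entries of $T$, with integer coefficients, all of the same degree, which is at most $mN$. Up to a common nonzero factor, they depend only on the flag, and they embed the variety of flags in a projective space. By Lemma \ref{l:GM}, the matrix $Y(\xi)$ defines the flag $F$.

The affine cone over $G(\bC)F$ is irreducible of dimension $e+1$, so some $e+1$ Pl\"ucker coordinates are algebraically independent on it. Let $\mathcal{P}$ be the $\bQ$-vector space of forms of degree $D_0$ in these coordinates. No nonzero element of $\mathcal{P}$ vanishes on $G(\bC)F$. As $e!\leq e^e\leq\beta^{N^2}$, we have
\begin{equation}\label{eq:lower}
\dim_\bQ\mathcal{P}=\binom{D_0+e}{e}>\frac{D_0^e}{e!}\geq\beta^{2N^2}D_0^{e-1}.
\end{equation}

\subsection{Elimination of the Gamma values}
Let $E$, $F_*$, and $\fn$ be as in Lemma \ref{l:param}. Choose a basis $Z_1,\dots,Z_{e'}$ of $\fn$ over $E$, where $e'=\dim H(\bC)F$. Choose also a basis of $V_E$, indexed by $A$, which defines the flag $F_*$ in the above sense.

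Apply $\exp(\sum t_iZ_i)$ to this basis, and express the resulting vectors in terms of the basis $(v_a)$ of Lemma \ref{l:Fermat}. This gives a matrix whose entries are polynomials of degree at most $w\leq m$ in $t=(t_1,\dots,t_{e'})$, with coefficients in $EK$. Now multiply the column indexed by $a$ by $\chi_a(U)^{-1}$, where $U=(U_1,\dots,U_\tau)$ are further indeterminates, and call the result $T(t,U)$. By Lemma \ref{l:Fermat}, the matrix $T(t,u_1,\dots,u_\tau)$ defines the flag $\exp(\sum t_iZ_i)F_*$ with respect to the basis $\omega(0)$. Indeed, the common factor $\pi^{m/2}$ does not affect the flag.

Evaluation at $T(t,U)$ is a $\bQ$-linear map from $\mathcal{P}$ to a space of Laurent polynomials over $EK$. By \eqref{eq:deficit}, these involve at most $e-1$ variables, and their exponents have absolute value at most $m^2ND_0$. The dimension of this space over $\bQ$ is at most
\[
4d\cdot N!\cdot(3m^2ND_0)^{e-1}\leq\beta^{N+1}(\beta^2D_0)^{e-1}\leq\beta^{2N^2}D_0^{e-1}.
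\]
Comparing with \eqref{eq:lower}, we obtain a nonzero $R\in\mathcal{P}$ such that $R(T(t,U))=0$ identically.

\subsection{Conclusion}
Specialising $U_j$ to $u_j$, we see that $R$ vanishes on $\exp(\fn_\bC)F_*$. By Lemma \ref{l:param}, it vanishes at $F$; that is, $R(Y(\xi))=0$. As a polynomial in the matrix entries, $R$ has rational coefficients and degree at most $D$. Proposition \ref{p:relations} now shows that $R$ vanishes on $Y(\xi)G(\bC)$, and hence on $G(\bC)F$. This contradicts the choice of $\mathcal{P}$. Therefore, $H=G$, and Theorem \ref{t:main} is proved. \qed


\section{Applications}\label{s:applications}
We finish by deriving the remaining statements of the introduction. In \S\ref{ss:explicit}, we check that the pencil in Theorem \ref{t:explicit} has large monodromy. In \S\ref{ss:congruence}, we give the algorithm of Theorem \ref{t:congruence}. In \S\ref{ss:conjectures}, we treat the Hodge and Mumford--Tate conjectures.

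\subsection{Proof of Theorem \ref{t:explicit} on explicit equations}\label{ss:explicit}
Let $b_i:=2^{i-1}$, $\varphi:=\sum b_i^{d-1}x_i$, and $g:=\varphi^d$. Then $2\|g\|\leq2^{md^2}$ and $md^2\kappa\leq2^{d^{6m}}$, so $n$ satisfies \eqref{eq:bound}. It remains to prove that $f+z\varphi^d$ has large monodromy.

Let $Z\subset\bP^{r+2}$ be the Fermat hypersurface $x_0^d+f=0$. Its section by the hyperplane $x_0=t\varphi$ is isomorphic to $X_{t^d}$. Thus, the monodromy group of this pencil of hyperplane sections is contained in that of $f+z\varphi^d$. By Lemma \ref{l:monodromy}, it is enough to show that it is a Lefschetz pencil.

\subsubsection{}
For an $m$-tuple $\zeta$ of $(d-1)$st roots of unity, let
\[
p_\zeta:=(\zeta_1b_1,\dots,\zeta_mb_m),\qquad\text{so that}\qquad \varphi(p_\zeta)=\sum_{i=1}^m\zeta_i\,2^{d(i-1)}.
\]
Up to scaling, these are exactly the nonzero points at which $df$ is proportional to $\varphi$. The last term of the sum dominates the others, so $\varphi(p_\zeta)\neq0$. Moreover, distinct $(d-1)$st roots of unity are at distance at least $4/(d-1)>2/(2^d-1)$. Considering the largest index at which two tuples differ, we see that $\zeta\mapsto\varphi(p_\zeta)$ is injective.

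\subsubsection{}
Since $\varphi(p_\zeta)\neq0$ for all $\zeta$, the axis $x_0=\varphi=0$ meets $Z$ transversally, and the member $\varphi=0$ of the pencil is smooth.

The singular points of $X_z$ are the points $[p_\zeta]$ with $z\,\varphi(p_\zeta)^{d-1}=-1$. If two tuples satisfy this equation, then by injectivity one is a scalar multiple of the other. Hence, $X_z$ has at most one singular point. At $p_\zeta$, the Hessian matrix of $f$ is invertible, while that of $z\varphi^d$ has rank one. The Hessian of $f+z\varphi^d$ therefore has rank at least $m-1$, so the singularity is an ordinary double point. \qed

\subsection{Proof of Theorem \ref{t:congruence} on congruences}\label{ss:congruence}
The discriminant $\disc$ of forms of degree $d$ in $m$ variables is a computable irreducible polynomial of degree $m(d-1)^{m-1}$. Consider the following condition on $g$:
\begin{equation}\label{eq:certificate}
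\disc(f+zg)\in\bQ[z]\ \text{ has $m(d-1)^{m-1}$ distinct roots}.
\end{equation}
It implies that the pencil is transversal to the discriminant hypersurface, and hence is a Lefschetz pencil \cite[\S 2.1]{Voisin}. By Lemma \ref{l:monodromy} and Theorem \ref{t:main}, the two finite checks \eqref{eq:certificate} and \eqref{eq:bound} certify that $nf+g=0$ is smooth and has maximal Mumford--Tate group.

Since $\disc(f)\neq0$, a general line through $f$ meets the discriminant transversally. Thus, \eqref{eq:certificate} defines a nonempty Zariski open set of forms. The integral forms congruent to $g_0$ modulo $M$ are Zariski dense, so by enumerating them we find a form $g$ in this open set. We then take a multiple $n$ of $M$ satisfying \eqref{eq:bound} and output $nf+g$. \qed

\subsection{Proof of Theorem \ref{t:conjectures}}\label{ss:conjectures}

\subsubsection{The Hodge conjecture}
The cohomology of $X$ is the direct sum of its primitive part $V$ and the span of the powers of the hyperplane class. By Theorem \ref{t:main}, the Hodge classes on $X^k$ are the $G$-invariants in $H^*(X,\bQ)^{\otimes k}$.

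By the first fundamental theorem of invariant theory, the invariants in $V^{\otimes j}$ are spanned by products of copies of the tensor in $V\otimes V$ dual to $\psi$. This holds for all $j$ in the symplectic case, and for $j<N$ in the orthogonal case. Up to sign, this tensor is the class of the diagonal of $X\times X$ minus a polynomial in the two hyperplane classes, so it is algebraic. This proves the Hodge conjecture in the stated range. Since $V^G=0$, the assertion about the Picard number also follows.

\subsubsection{The Mumford--Tate conjecture}
We use the following theorem of Cadoret and Tamagawa \cite[Theorem 1.1]{CT}. Let $S$ be a smooth geometrically connected curve over $\bQ$, and let $\rho$ be an $\ell$-adic representation of $\pi_1(S)$. If the image of the geometric fundamental group has perfect Lie algebra, then for all but finitely many points of $S(\bQ)$, the image of the Galois group at that point is open in the image of $\rho$.

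Take $S$ to be the set of $z$ for which $X_z$ is smooth, and $\rho$ the representation on primitive cohomology. The Lie algebra of the geometric image is a nonzero subspace of $\mathrm{Lie}(G)\otimes\bQ_\ell$. By large monodromy, it is stable under $G$, so it is the whole of this simple Lie algebra. The theorem therefore applies.

Consequently, for all but finitely many $n$, the $\ell$-adic algebraic monodromy group of $V_{1/n}$ contains $G_{\bQ_\ell}$. It consists of similitudes of $\psi$, and the multiplier of the Galois action is a nonzero power of the cyclotomic character. Its neutral component is thus $(\bGm\cdot G)_{\bQ_\ell}$. By Theorem \ref{t:main}, this is the base change of the Mumford--Tate group as soon as $n$ satisfies \eqref{eq:bound}. \qed


\end{document}
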